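# Rationally connected manifolds carry Hermitian metrics of positive holomorphic sectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact complex manifold containing a very free rational curve has a Hermitian metric whose holomorphic sectional curvature, real bisectional curvature and second Chern–Ricci curvature are all positive. The negative part of its bisectional curvature can be made arbitrarily small relative to its holomorphic sectional curvature. Consequently, a compact Kähler manifold is rationally connected if and only if it has a Hermitian metric of positive real bisectional curvature, and if and only if it has one of positive second Chern–Ricci curvature. The main tool is a corrugation lemma for the Chern curvature.

## 1. Introduction

Let $g$ be a Hermitian metric on a connected complex $n$-manifold $X$. Write $R_g(v,u)=R(v,\bar v,u,\bar u)$ for its Chern curvature, where $v$ is the direction of differentiation. The holomorphic sectional curvature of a unit vector $u$ is $R_g(u,u)$. For a unitary frame $(e_i)$, the second Chern–Ricci curvature is $\mathrm{Ric}^{(2)}(u)=\sum_iR_g(e_i,u)$. It is the mean curvature of $(T_X,g)$ with respect to $g$ itself.

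Following Yang–Zheng [YZ], $g$ has *positive real bisectional curvature* if $\sum t_it_jR_g(e_i,e_j)>0$ for all unitary frames and all $t_i\ge0$, not all zero. This implies positive holomorphic sectional curvature, and for Kähler metrics the two conditions are equivalent.

### Known results

A compact Kähler manifold is projective and rationally connected if it has any one of the following:

- a Kähler metric of positive holomorphic sectional curvature (Yau's conjecture, proved by Heier–Wong [HW] and Yang [Y1]);
- a Hermitian metric with $\mathrm{Ric}^{(2)}>0$ (Yang [Y1, Corollary 1.5]);
- a Hermitian metric of positive real bisectional curvature (S. Zhang–X. Zhang [ZZ1]).

Converses were known for weaker conditions. Li–Zhang–Zhang [LZZ] proved that the tangent bundle of a rationally connected manifold has a metric of positive mean curvature with respect to a second metric. The nonpositive counterpart is due to C. Zhang–X. Zhang [ZZ2]. Qing–Sun–Zhou [QSZ] strengthened the result of [LZZ] to uniform RC-positivity: at each point there is *some* direction $v$ with $R_g(v,\cdot)>0$.

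Positive holomorphic sectional curvature was known on special classes of manifolds. These include Hirzebruch surfaces [Hi] and projective bundles over known examples [AHZ]. S. Zhang [Z] recently added projective toric manifolds and their blow-ups at points, and hence all rational surfaces. These metrics are Kähler. I know of no earlier result, Kähler or Hermitian, that covers all Fano manifolds or all rational threefolds.

### New results

A *very free rational curve* is a holomorphic map $f:\mathbb P^1\to X$ with $f^*T_X$ ample. A projective manifold contains one exactly when it is rationally connected [Ko, IV.3].

**Theorem A.** *Let $X$ be a compact complex manifold containing a very free rational curve. For every $\epsilon>0$ there is a smooth Hermitian metric $g$ on $X$ such that:*

1. *$g$ has positive real bisectional curvature, and hence positive holomorphic sectional curvature;*
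2. *$\mathrm{Ric}^{(2)}(g)>0$;*
3. *$R_g(v,u)>-\epsilon R_g(u,u)$ for all unit vectors $u,v$ at the same point.*

Statement 3 is sharp: with $\epsilon=0$ it forces $X=\mathbb P^n$, by Mori's theorem [Mo]. Combining Theorem A with [Y1] and [ZZ1] gives the following characterization.

**Corollary B.** *For a compact Kähler manifold $X$ the following are equivalent:*

1. *$X$ is projective and rationally connected;*
2. *$X$ has a Hermitian metric of positive real bisectional curvature;*
3. *$X$ has a Hermitian metric of positive second Chern–Ricci curvature.*

**Corollary C.** *Metrics as in Theorem A exist on:*

1. *every Fano manifold;*
2. *every smooth blow-up of a compact Kähler manifold of positive holomorphic sectional curvature;*
3. *compact complex threefolds with any prescribed finitely presented fundamental group.*

The manifolds in 1 and 2 are rationally connected, by [Ko, V.2] and [Y1] respectively. For 3, use Taubes's twistor spaces [Ta], whose twistor lines have normal bundle $\mathcal O(1)^{2}$. Part 2 answers the Hermitian version of Yau's blow-up question [Yau, Problem 67].

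The metric in Theorem A cannot be Kähler unless $X$ is Fano. We do not settle the Kähler version of Yau's question. Nor do we decide whether positive Hermitian holomorphic sectional curvature alone forces a compact Kähler manifold to be rationally connected (compare [Y2, Conjecture 1.9]).

### Method

Section 3 shows that a $C^0$-small corrugation can increase the curvature along the kernel of a $(1,0)$-form $\theta$, at the cost of a large multiple of $|\theta|^2$. A conformal factor whose Levi form has a single large eigenvalue can pay this cost. The corrugation is in the spirit of Nash [Na]. The use of profiles that are small in $L^1$ but not in $L^2$ is borrowed from intermittent convex integration [BV].

No conformal factor can pay near its own maximum. We place that maximum near a rational curve of high degree; very free curves are also the starting point of [QSZ]. Section 4 constructs a positively curved model near this curve, with a long neck along which the conformal factor can build up a large slope. Section 5 moves the model into $X$, and Section 6 completes the proof.

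## 2. Conventions

Hermitian forms are written as quadratic functions of a $(1,0)$-vector, for example $g(v)$ and $\partial\bar\partial f(v)=\sum f_{j\bar k}v^j\bar v^k$. For a $(1,0)$-form $\theta$, the symbol $|\theta|^2$ denotes the form $v\mapsto|\theta(v)|^2$, and $\|\theta\|_g$ denotes the pointwise norm. In holomorphic coordinates, with $u,v$ constant,
$$R_g(v,u)=-\partial_v\partial_{\bar v}\,g(u)+\|\partial_vg(u,\cdot)\|_g^2. \tag{2.1}$$

A *pair* $(V,U)$ at $x$ consists of a list $V=(v_1,\dots,v_{2n})$ in $T_xX$ and its sublist $U=(v_1,\dots,v_n)$. Zero entries are allowed. A Hermitian form $\beta$ is evaluated on a list by summing over the entries. Thus $\beta(U)\le\beta(V)$ if $\beta\ge0$. Put
$$R_g(V,U)=\sum_{v\in V,\ u\in U}R_g(v,u),\qquad h_g(V,U)=\frac{R_g(V,U)}{g(U)}.$$
Then
$$h_{e^{-f}g}(V,U)=h_g(V,U)+\partial\bar\partial f(V). \tag{2.2}$$
A pair is *$L$-admissible* if $0<g(V)\le L\,g(U)$. The metric is *$L$-positive* if $h_g>0$ on all $L$-admissible pairs.

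**Theorem 2.1.** *A compact complex manifold containing a very free rational curve has an $L$-positive metric for every $L\ge1$.*

This implies Theorem A, with $L=\max(n,1+1/\epsilon)$. Omitting zero entries, take $V=U=(\sqrt{t_i}\,e_i)$ for statement 1. For statement 2, take $U=(u)$ and let $V$ be a unitary frame containing $u$. For statement 3, take $U=(u)$ and $V=(u,\epsilon^{-1/2}v)$.

We use two standard facts.

**Openness.** Over a compact set, the admissible pairs with $g(U)=1$ form a compact set. Strict curvature inequalities on them therefore survive $C^2$-small perturbations of the data.

**Quotients.** Suppose that $(T_X,g)$ is a holomorphic Hermitian quotient of an orthogonal sum $\bigoplus E_j$, where $E_j$ has curvature $\beta_j\otimes\mathrm{Id}$. Lift each entry of $U$ with minimal norm, and let $Y_j$ be the total squared norm of the $E_j$-components. Curvature increases in quotients, so
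$$R_g(V,U)\ge\sum_j\beta_j(V)\,Y_j. \tag{2.3}$$

## 3. The corrugation lemma

Consider a metric $g$, forms $\theta_i$ of type $(1,0)$, real functions $\varphi_j$, and a function $\lambda>0$. We call these data *$K$-bounded* on a set $S$ if each $x\in S$ has holomorphic coordinates in which, at $x$:

- $K^{-1}I\le(g_{j\bar k})\le KI$, and the coefficients of $\theta_i$ and $\partial\varphi_j$ have modulus at most $K$;
- for $l=1,2$, the derivatives of order $l$ of $\log\lambda$ and of the coefficients of $g,\theta_i,\partial\varphi_j$ have modulus at most $K\lambda^{l/2}$.

No lower bound on the size of the charts is required.

**Proposition 3.1.** *Given $n,m,L,K$ and $\eta\in(0,1)$, there is a constant $\Lambda$ with the following property. Let $\theta_1,\dots,\theta_m$ have compact support, and let $(g,\theta_1,\dots,\theta_m,\varphi_1,\dots,\varphi_m,\lambda)$ be $K$-bounded on $S=\bigcup\operatorname{supp}\theta_i$. Then there is a metric $g'$ such that:*

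*(a) $g'=g$ outside $S$, and $(1-\eta)g\le g'\le(1+\eta)g$;*

*(b) the data with $g'$ in place of $g$ are $\Lambda$-bounded on $S$, in the same coordinates;*

*(c) for all pairs that are $L$-admissible for $g$,*
$$h_{g'}(V,U)\ge h_g(V,U)+\lambda\Big(\sum_{i,j}\|\theta_i\|_g^2\,|\partial\varphi_j|^2(U)-\eta\,g(U)-\Lambda\sum_i|\theta_i|^2(U)\Big).$$

*Proof.* **Step 1: $m=1$ and $\lambda=1$.** Put $\alpha=\partial\varphi$, $\sigma=\|\theta\|_g^2$ and $\tilde\theta=\sigma\theta$. Then $\|\tilde\theta\|_g^2=\sigma^3$. The form $\tilde\theta$ and its first derivatives are $O(\sigma)$, and its second derivatives are $O(1)$. Here $O(\cdot)$ depends only on $n,L,K$.

Let $p_1,p_2,p_3$ be smooth real $1$-periodic functions, to be chosen below. For large $M$ define
$$g'=g+\frac{p_1(M\varphi)}{M}\,2\operatorname{Re}\big(\alpha\,\overline{\tilde\theta}\big)-\frac{p_2(M\varphi)}{M^2}\,\sigma^3|\alpha|^2-\frac{p_3(M\varphi)}{M^2}\,\sigma g .$$
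Normalize $g(U)=1$. Below, the derivatives of the $p_j$ are evaluated at $M\varphi$. The symbol $o(1)$ denotes a term tending uniformly to $0$ as $M\to\infty$ with the $p_j$ fixed. The constants in $O_M$ and $C_M$ may depend on $M$ and the $p_j$.

We have $g'=g+o(1)$. For $v\in V$ and $u\in U$,
$$\partial_vg'(u,\cdot)=\partial_vg(u,\cdot)+p_1'\,\alpha(v)\big(\alpha(u)\overline{\tilde\theta}+\tilde\theta(u)\bar\alpha\big)+o(1)$$
and
$$\begin{aligned}\partial_v\partial_{\bar v}g'(u)={}&\partial_v\partial_{\bar v}g(u)-p_2''\sigma^3|\alpha(v)|^2|\alpha(u)|^2-p_3''\sigma|\alpha(v)|^2g(u)\\&+O\big(\sigma|p_1'||\alpha(v)||\alpha(u)|\big)+O_M(|\theta(u)|)+o(1).\end{aligned}$$
In the second formula, the $O$-term arises when one derivative falls on $p_1(M\varphi)$ and the other on $\tilde\theta$. Every other term involving $p_1$ either is $o(1)$ or contains $\tilde\theta(u)$, or its conjugate, undifferentiated.

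Insert these formulas in (2.1) and sum. Since $\sum_{v,u}|\alpha(v)||\alpha(u)|\le 2n|\alpha|^2(V)$, we obtain, with $C_0=C_0(n,L,K)$,
$$\begin{aligned}h_{g'}\ge h_g&+(p_1'^2+p_2'')\,\sigma^3\,|\alpha|^2(V)\,|\alpha|^2(U)+(p_3''-C_0|p_1'|)\,\sigma\,|\alpha|^2(V)\\&-C_M\sqrt{|\theta|^2(U)}-o(1).\end{aligned}\tag{3.1}$$

The numbers $\sigma$ and $x=|\alpha|^2(U)$ are bounded. So we can choose $A$ such that $A\sigma^3x^2\ge\sigma x-\eta/4$ always holds. Next choose $p_1$ with $\int_0^1p_1'^2=A$, and a smooth periodic function $q\ge|p_1'|$. By concentrating $p_1'$ on short intervals, we can make $\bar q=\int_0^1q$ as small as we wish. Solve
$$p_2''=A-p_1'^2,\qquad p_3''=C_0(q-\bar q).$$
Both right sides have mean zero, so periodic solutions exist.

The first added term in (3.1) is now at least $\sigma x-\eta/4$. The second is at least $-\eta/4$ if $\bar q$ is small. Fix $M$ so large that (a) holds and the $o(1)$ term is at most $\eta/4$. The inequality $C_Mt\le\eta/4+C_M^2t^2/\eta$ then gives (c). All choices depend only on $n,L,K,\eta$, so (b) follows from the formula for $g'$.

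**Step 2: iteration.** By (b), Step 1 can be repeated a bounded number of times, with $\eta$ replaced by a small $\eta'$. By (a), the intermediate metrics stay close to $g$. Hence $L$-admissible pairs for $g$ are $2L$-admissible for them, and measuring $\|\theta_i\|$ with $g$ costs only $O(\eta')g(U)$. Applying Step 1 to each of the $m^2$ couples $(\theta_i,\varphi_j)$ proves the proposition for $\lambda=1$.

**Step 3: general $\lambda$.** Choose a smooth function $\zeta$ supported in $(-1,1)$ with $\sum_{r\in\mathbb Z}\zeta(t-r)^2=1$. Put
$$\theta_i^{(r)}=\zeta(\log\lambda-r)\,(\lambda e^{-r})^{1/2}\,\theta_i .$$
Multiply the coordinates by $e^{r/2}$. The data $(e^rg,\ e^{r/2}\theta_i^{(r)},\ e^{r/2}\varphi_j,\ 1)$ are then bounded independently of $r$ on the supports of the $\theta_i^{(r)}$. Also $h_{e^rg}=h_g$.

The supports belonging to distinct even $r$ are disjoint, and likewise for odd $r$. Apply Step 2 for all even $r$ at once, and then for all odd $r$. Since $\sum_re^r|\theta_i^{(r)}|^2=\lambda|\theta_i|^2$, the proposition follows. ∎

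## 4. A model near a rational curve

### 4.1. Setup

Fix $n=k+1\ge2$ and $B,L\ge1$. In this section $c,C$ denote positive constants depending only on $n,B,L$. Let $d,a_1,\dots,a_k$ be positive integers with $b_i=a_i/d\in[1,B]$. Let
$$N=\big((\mathbb C^2\setminus0)\times\mathbb C^k\big)/\mathbb C^*,\qquad t\cdot(z,w)=(tz,t^{a_i}w_i).$$
This is the total space of $\bigoplus\mathcal O(a_i)$ over $\mathbb P^1$. Let $\Gamma$ be its zero section. Put
$$\omega=\partial\bar\partial\log|z|^2,\qquad E=\sum a_iw_i\partial_{w_i},\qquad D_s(z,w)=(e^{-s/2}z,w).$$
Fix smooth $(1,0)$-forms $\theta_1,\theta_2$ on $\mathbb P^1$ with $|\theta_1|^2+|\theta_2|^2=\omega$, and pull them back to $N$.

For $w\ne0$ define $r(w)$ by $\sum|w_i|^2e^{-b_ir}=1$, and set
$$\tau=\frac rd-\log|z|^2,\qquad m_i=|w_i|^2e^{-b_ir},\qquad \Omega_i=e^{-b_ir}|dw_i-b_iw_i\partial r|^2,\qquad\Omega=\partial\bar\partial r .$$
These descend to $N\setminus\Gamma$. We have $\partial\tau(E)=1$ and $\tau\circ D_s=\tau+s$. Direct differentiation, together with $\sum m_i=1$, gives
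$$\partial\bar\partial m_i=\Omega_i-b_im_i\Omega,\quad|\partial m_i|^2=m_i\Omega_i,\quad\Omega=\frac{\sum\Omega_i}{\sum b_im_i},\quad\partial\bar\partial\tau=\frac\Omega d-\omega. \tag{4.1}$$
Let $g_{\rm cyl}=\sum e^{-b_ir}|dw_i|^2$ and $g_P(v)=\min_{t\in\mathbb C}g_{\rm cyl}(v-tE)$. The form $g_P$ also descends, and
$$g_P\le\sum\Omega_i\le Cg_P,\qquad |\partial r|^2\le g_{\rm cyl}.$$

**Product charts.** For a unit vector $w^0\in\mathbb C^k$, let $\Sigma$ be a small ball about $w^0$ in the affine hyperplane orthogonal to $w^0$. It is transverse to $E$, so $(\mathbb C^2\setminus0)\times\Sigma\to N\setminus\Gamma$ is a local biholomorphism. Every point of $N\setminus\Gamma$ is the image of some $(z,w^0)$.

The parameters $(b,w^0)$ range over a compact set. Hence, in these charts, $\tau\to-\log|z|^2$ smoothly and uniformly as $d\to\infty$. On $\Sigma$ the form $g_P$ is a metric. It is a quotient of a sum of line bundles with curvatures $b_i\Omega\ge g_P/B$, so (2.3) gives
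$$R_{g_P}(v,u)\ge B^{-1}g_P(v)\,g_P(u). \tag{4.2}$$

**Proposition 4.1.** *There are constants $c_0,K_0,\ell>0$, depending only on $n,B,L$, such that the following holds for all large $d$. There are a metric $g$ and a function $\chi$ on $N$, and functions $\rho,\varphi_0,\dots,\varphi_k$ on $N\setminus\Gamma$, with these properties.*

*(i) The metric $e^\chi g$ is $L$-positive on $N$. The function $\rho+\tau$ is bounded, and $\rho\circ D_s=\rho-s$.*

*(ii) On $\{\tau\ge7\}$, every $L$-admissible pair satisfies*
$$h_g(V,U)-\partial\bar\partial\chi(V)\ge2c_0\,g(U),$$
$$d\,\partial\bar\partial\rho(V)-|\partial\rho|^2(V)+\sum_{i,j}\|\theta_i\|_g^2|\partial\varphi_j|^2(U)\ge\frac d2\sum_i|\theta_i|^2(U)+2g(U).$$

*(iii) On $\{\tau\ge7\}$, the tensors $g,\theta_i,\partial\varphi_j,\partial\rho,\partial\chi$ are $D_\ell$-invariant. At each point there are holomorphic coordinates in which $g\ge K_0^{-1}I$ and the $2$-jets of these tensors are bounded by $K_0$.*

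Here and below, $d$ in front of $\partial\bar\partial\rho$ is the integer $d$. The proof needs two lemmas.

### 4.2. The core

**Lemma 4.2.** *There is $\varepsilon=\varepsilon(n,B,L)\in(0,1)$ such that, for large $d$, there is an $L$-positive metric $g^c$ on $\Gamma\cup\{\tau\le3\}$. As $d\to\infty$, these metrics converge smoothly and uniformly in the product charts, on $1\le\tau\le2$, to*
$$\omega+\big(1+\exp(\varepsilon e^{-\tau})\big)^{-1}|\partial\tau|^2+g_P,\qquad\tau=-\log|z|^2 .$$

*Proof.* Fix a smooth convex function $\vartheta$ with $\vartheta=0$ on $(-\infty,-1]$, $\vartheta'>0$ on $(-1,\infty)$, and $\vartheta(t)=t$ on $[1,\infty)$. Put $t=d\cdot\tau$, $\hat t=\vartheta(t)$ and $\hat\tau=\hat t/d$. The last two functions extend smoothly by zero across $\Gamma$. Set
$$\Pi=1+d^2e^{-\hat t/2},\qquad W_i=|z|^{2a_i}e^{b_i\hat t}\,\Pi,\qquad\psi=\varepsilon e^{-\hat\tau}.$$
A covector on $N$ has the form $\xi=\sum\xi_jdz_j+\sum\eta_idw_i$ with $\sum\xi_jz_j+\xi(E)=0$. Define a metric $g$ by its dual norm:
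$$\|\xi\|_g^2=|z|^2\sum|\xi_j|^2+\sum W_i|\eta_i|^2+e^\psi|\xi(E)|^2. \tag{4.3}$$
For $t\ge1$ we have $W_i=e^{b_ir}\Pi$. On $1\le\tau\le2$, we have $\Pi\to1$ smoothly as $d\to\infty$, and the constraint on $\xi$ tends to $\sum b_iw_i\eta_i=0$. This gives the stated limit.

Formula (4.3) is the quotient metric from $\mathcal O(1)^2\oplus\bigoplus\mathcal O(a_i)\oplus\mathcal O$. The vector dual to $\xi$ is $u=u_1+u_2+u_3$, where
$$u_1=|z|^2\sum\bar\xi_j\partial_{z_j},\qquad u_2=\sum W_i\bar\eta_i\partial_{w_i},\qquad u_3=e^\psi\,\overline{\xi(E)}\,E .$$
Given an admissible pair, let $Y_1,Y_2,Y_3$ be the three terms of (4.3), summed over the covectors dual to the entries of $U$. Then
$$g(U)=Y_1+Y_2+Y_3,\qquad Y_1=\omega(U)+e^{-\psi}Y_3,\qquad Y_3\le Cd^2Y_2/\Pi. \tag{4.4}$$
The last inequality follows from Cauchy–Schwarz and $\sum|w_i|^2/W_i\le1/\Pi$.

Put
$$\hat\omega=\omega+\partial\bar\partial\hat\tau=(1-\vartheta')\omega+\vartheta'\,\Omega/d+d\cdot\vartheta''|\partial\tau|^2\ge0.$$
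The function $b_i\hat t+\log\Pi$ is convex in $\hat t$, with derivative in $[b_i-\frac12,b_i]$. Hence $\partial\bar\partial\log W_i\ge\frac d2\hat\omega$. By (2.3),
$$R_g(V,U)\ge\omega(V)Y_1+\tfrac d2\,\hat\omega(V)Y_2+\psi\,\big(|\partial\hat\tau|^2+\omega-\hat\omega\big)(V)\,Y_3. \tag{4.5}$$

*Case 1: $\varepsilon Y_3>\frac d4Y_2$.* By (4.4), $\Pi\le C\varepsilon d$. For large $d$ this forces $t>1$, so $\hat\tau=\tau$ and $\hat\omega=\Omega/d$. Decompose any vector as $v=v_1+v_2+v_3$ in the way above. Then $\Omega(v)=\Omega(v_2)\le Cg_{\rm cyl}(v_2)\le C\Pi\,g(v)$. Therefore
$$\hat\omega(V)\le C\varepsilon\,g(U).$$
On the other hand,
$$\partial\tau(u)=(1+e^\psi)\overline{\xi(E)}+\partial r(u_2)/d,\qquad\sum_{u\in U}|\partial r(u_2)|^2\le\Pi Y_2\le CY_3 .$$
So $|\partial\tau|^2(U)\ge cY_3$ for large $d$. With (4.4) this gives $(|\partial\tau|^2+\omega)(U)\ge c\,g(U)$. These constants do not depend on $\varepsilon$. Thus (4.5) is positive once $\varepsilon$ is fixed small enough.

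*Case 2: $\varepsilon Y_3\le\frac d4Y_2$.* Since $\psi\le\varepsilon$,
$$R_g(V,U)\ge\omega(V)Y_1+\tfrac d4\,\hat\omega(V)Y_2+\psi\,(|\partial\hat\tau|^2+\omega)(V)\,Y_3\ge0 .$$
Suppose that $R_g(V,U)=0$ at a point with $t>-1$. If $Y_3>0$, then $Y_2>0$. Then $\omega$, $\Omega$ and $|\partial\tau|^2$ all vanish on $V$, so $V=0$, which is impossible.

Hence $Y_3=0$. Now $Y_1=\omega(U)\le\omega(V)$ forces $Y_1=0$. So $Y_2>0$, and $\Omega(U)=\omega(U)=0$. Each $u\in U$ is therefore a multiple of $E$. But $Y_3=0$ says that each $u$ is orthogonal to $E$. Thus $U=0$, again a contradiction.

It follows that $R_g(V,U)\ge0$ on admissible pairs. Equality can hold only over $\Gamma\cup\{t\le-1\}$. There $\hat\omega=\omega$, so equality also forces $\omega(V)=0$, meaning that $V$ is tangent to a fibre of $N\to\mathbb P^1$.

Let $f_0$ be $\sum|w_i|^2|z|^{-2a_i}$ times a cutoff equal to $1$ for $t\le0$ and to $0$ for $t\ge1$. Then $\partial\bar\partial f_0(V)>0$ in every case of equality. By compactness and (2.2), $g^c=e^{-sf_0}g$ is $L$-positive for small $s>0$. ∎

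### 4.3. The neck

In the next lemma we work on $\mathbb C^2\setminus0$ with $\tau=-\log|z|^2$. Thus $\partial\bar\partial\tau=-\omega$. Pairs still have lengths $2n$ and $n$.

**Lemma 4.3.** *On $\{\tau\ge0\}$ there are a function $\chi(\tau)$ and a metric of the form*
$$G=\omega+\beta(\tau,[z])\,|\partial\tau|^2+2\operatorname{Re}\Big(\partial\tau\cdot\overline{\gamma_1(\tau)\theta_1+\gamma_2(\tau)\theta_2}\Big) \tag{4.6}$$
*with the following properties.*

1. *For $\tau\le2$, we have $\chi=\gamma_i=0$ and $\beta=(1+\exp(\varepsilon e^{-\tau}))^{-1}$.*
2. *For $\tau\ge7$, the functions $\beta,\gamma_i$ have a common period $\ell$ in $\tau$, and $\chi'$ is constant.*
3. *On the pairs with $G(U)\le1$ and $G(V)\le L$, the quantity*
$$J=R_G(V,U)+B^{-1}(1-G(U))^2-\partial\bar\partial\chi(V)$$
*has a positive lower bound.*

*Proof.* Choose a smooth convex nonincreasing function $\psi$ which equals $\varepsilon e^{-\tau}$ on $[0,2]$, has $\psi''>0$ on $[0,5)$, and is constant on $[5,\infty)$. Put
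$$G_0=\omega+(1+e^\psi)^{-1}|\partial\tau|^2.$$
Its dual norm is $|z|^2\sum|\xi_j|^2+e^\psi|\sum\xi_jz_j|^2$. Since $\partial\bar\partial\psi\ge\psi''|\partial\tau|^2$, inequality (2.3) gives
$$R_{G_0}(V,U)\ge c\,\omega(V)G_0(U)+c\,\psi''\,|\partial\tau|^2(V)\,|\partial\tau|^2(U).$$
So for $G_0$ and $\chi=0$ we have $J\ge0$. Equality is possible only where $\tau\ge5$, and only on the set
$$Z=\{G_0(U)=1,\ \omega(V)=0\}.$$

Choose $\chi$ with $\chi=0$ on $[0,2]$, with $\chi'>0$ and $\chi''\le0$ on $[3,\infty)$, with $\chi''<0$ on $[5,6]$, and with $\chi''=0$ on $[7,\infty)$. Multiply it by a small positive constant, so that $J>0$ still holds for $\tau\le3$. Let $\mu=\chi'(7)>0$. For $\tau\ge3$,
$$-\partial\bar\partial\chi=\chi'\omega-\chi''|\partial\tau|^2\ge\mu\omega .$$
Now $J>0$ on all of $\{\tau\le6\}$.

To treat $\tau\ge6$, put $\Theta=e^{i\nu\tau}\theta_1+e^{-i\nu\tau}\theta_2$. Let $b(\tau,[z])$ be a real function of period $\ell=2\pi/\nu$ in $\tau$. Both $\nu$ and $b$ are chosen below. Define
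$$G=G_0+\kappa(\tau)\big(2s\operatorname{Re}(\partial\tau\cdot\overline\Theta)+s^2b\,|\partial\tau|^2\big),$$
where $\kappa=0$ for $\tau\le5$ and $\kappa=1$ for $\tau\ge6$. For small $s>0$, positivity of $J$ persists on $\{\tau\le6\}$. By periodicity and compactness, it remains to prove that
$$R_G(V,U)+\mu\,\omega(V)>0$$
for $\tau\ge6$, for all pairs in a fixed small neighbourhood of $Z$, and for all small $s>0$.

After a unitary change of $z$, use the coordinates $y=z_2/z_1$ and $\zeta=-\log z_1$ at a point with $y=0$. Then $\tau=\zeta+\bar\zeta-\log(1+|y|^2)$. Write $v=p\partial_\zeta+q\partial_y$ and $u=p'\partial_\zeta+q'\partial_y$. Let $\beta_0$ be the constant value of $(1+e^\psi)^{-1}$. Identify $\Theta$ with its $dy$-coefficient, and denote $\tau$-derivatives by dots. With $O_j=O((s+\sqrt{\omega(V)})^j)$, differentiation gives
$$\partial_v\partial_{\bar v}G(u)=2s|p|^2\operatorname{Re}\big(p'\,\overline{\ddot\Theta q'}\big)+s^2\ddot b\,|p|^2|p'|^2+O_3,$$
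$$\partial_vG(u,\partial_y)=p'\big(sp\,\overline{\dot\Theta}-\beta_0q\big)+O_2,\qquad\partial_vG(u,\partial_\zeta)=O_2 .$$
Put $P=|\partial\tau|^2(V)$ and $P'=|\partial\tau|^2(U)$. Near $Z$, both lie between positive constants. By (2.1),
$$R_G(V,U)\ge P'\sum_{v\in V}\big|sp\,\overline{\dot\Theta}-\beta_0q\big|^2-2sP|\ddot\Theta|\sqrt{P'\omega(V)}-s^2\ddot b\,PP'+O_3 .$$
For $0<c\le\frac12$ we have $|x-x'|^2\ge c|x|^2-2c|x'|^2$. Apply this to the first term with $c$ small, and apply Young's inequality to the second. We get
$$R_G(V,U)+\mu\,\omega(V)\ge s^2PP'\big(c|\dot\Theta|^2-C|\ddot\Theta|^2-\ddot b\big)+\tfrac\mu2\,\omega(V)+O_3,$$
where $c,C$ are independent of $\nu$ and $b$.

The mean of $c|\dot\Theta|^2-C|\ddot\Theta|^2$ over a period is $c\nu^2-C\nu^4$. Fix $\nu>0$ so small that this is positive. Then choose the smooth periodic function $b$ so that the bracket equals this mean identically. The right side is now positive when $s>0$ and $\omega(V)$ are small. ∎

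### 4.4. Proof of Proposition 4.1

Read (4.6) and $\chi(\tau)$ on $N$, using the function $\tau$ of §4.1, and extend $\chi$ by zero. Put $g=g^c$ on $\Gamma\cup\{\tau\le1\}$ and $g=G+g_P$ on $\{\tau\ge2\}$. Interpolate between them with a fixed cutoff in $\tau$.

On $\{\tau\ge1\}$, the metric $g$ converges in the product charts to the product metric $G\oplus g_P$ as $d\to\infty$. By periodicity, only a compact range of $\tau$ need be considered. For the product metric and a pair normalized by $(G+g_P)(U)=1$, inequality (4.2) gives $h-\partial\bar\partial\chi(V)\ge J$. Here $J$ is evaluated on the projection of the pair to $\mathbb C^2\setminus0$. Lemmas 4.2 and 4.3 and openness now show that $e^\chi g$ is $L$-positive. They also give the first inequality of (ii), with $c_0$ independent of $d$.

For a small $\delta>0$ and $d\ge1/\delta$, put
$$\rho=-\tau+\frac1d\sum_i\log(m_i+\delta),\qquad\varphi_0=\frac\tau{\sqrt\delta},\qquad\varphi_i=\frac{m_i}\delta\quad(1\le i\le k).$$
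On $\{\tau\ge7\}$, formulas (4.1) give
$$d\,\partial\bar\partial\rho-|\partial\rho|^2\ge d\cdot\omega+\sum_i\frac{\delta\,\Omega_i}{(m_i+\delta)^2}-Cg,$$
with $C$ independent of $\delta$ and $d$. For every $m\ge0$,
$$\frac{\delta}{(m+\delta)^2}+\frac m{\delta^2}\ge\frac1{4\delta}.$$
Also $\sum\|\theta_i\|_g^2\ge1$, as one sees by evaluating on a unit vector killed by $\partial\tau$ and $g_P$. So the left side of the second inequality of (ii) is at least
$$\frac d2\,\omega(U)+\frac1{4\delta}\Big(\omega+|\partial\tau|^2+\sum\Omega_i\Big)(U)-CL\,g(U).$$
Since $\omega+|\partial\tau|^2+\sum\Omega_i\ge cg$, a small $\delta=\delta(n,B,L)$ proves (ii). The statements about $\rho$ in (i) are immediate. Finally, (iii) follows from periodicity and the uniform bounds in the product charts. ∎

## 5. Moving the model into $X$

The Fubini–Study metric is $L$-positive for every $L$. So we assume from now on that $X\ne\mathbb P^n$, and in particular that $n\ge2$.

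**Lemma 5.1.** *There is a constant $B$ such that, for arbitrarily large $d$, the manifold $X$ contains a smooth rational curve $\Gamma$ with normal bundle $\bigoplus\mathcal O(a_i)$ and $d\le a_i\le Bd$.*

*Proof.* Let $f$ be very free, and suppose first that $n\ge3$. Compose $f$ with a self-map of $\mathbb P^1$ of degree $d\ge2$. All summands of the pulled-back tangent bundle then have degree at least $d$. The deformation space of this map is smooth, and the degree bound persists for nearby maps by semicontinuity.

Evaluation at two distinct points and evaluation of a $1$-jet are both submersions. Since $n\ge3$, a dimension count shows that a general nearby map is an embedding, as in [Ko, II.3.14]. Its normal bundle is a quotient of the pulled-back tangent bundle. Hence $a_i\ge d$, and $\sum a_i=d\deg f^*T_X-2$.

If $n=2$, the image of $f$ has positive self-intersection. So $X$ is projective and rationally connected, hence rational. It is therefore a Hirzebruch surface or an iterated blow-up of one. Take a section of large self-intersection $d$ that avoids the blown-up points. ∎

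Let $N$ be the total space of the normal bundle of such a curve. The next lemma is a Poincaré–Dulac argument. It works because the weights of $D_s$ are proportional to the degrees $a_i$.

**Lemma 5.2.** *There are biholomorphisms $\Phi_0,\Phi_\infty$ from neighbourhoods in $N$ of the two standard affine charts of $\Gamma$ onto open subsets of $X$, equal to the identity on $\Gamma$, such that*
$$D_s\Phi_\infty^{-1}\Phi_0D_{-s}\to\mathrm{id}\qquad(s\to+\infty)$$
*locally uniformly on $N|_{\mathbb C^*}$.*

*Proof.* The two affine charts are Stein, so they have holomorphic tubular neighbourhoods in $X$ [Si]. This gives coordinates $(y,w)$ and $(y',w')$ with
$$y'=y^{-1}+O(w),\qquad y^{a_i}w_i'=w_i+\sum_{|I|\ge2}c_{i,I}(y)w^I,\qquad c_{i,I}\in\mathcal O(\mathbb C^*).$$
Replace $w_i$ by $w_i+p(y)w^I$ and $w'_i$ by $w_i'+q(y')w'^I$, with $p,q$ entire. This adds
$$-p(y)+y^{a_i-a\cdot I}q(1/y)$$
to $c_{i,I}$, and changes no other coefficient $c_{j,I'}$ with $|I'|\le|I|$. If $a\cdot I\le a_i$, Laurent expansion lets us make $c_{i,I}=0$. There are finitely many such $(i,I)$, and we remove them in order of increasing $|I|$.

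In these coordinates $D_{-s}$ multiplies $w_i$ by $e^{-a_is/2}$. Conjugation therefore multiplies each remaining $c_{i,I}$ by $e^{(a_i-a\cdot I)s/2}$, which tends to $0$. The $O(w)$ term tends to $0$ as well. ∎

**Proposition 5.3.** *Given $X$ and $L$, there are constants $c_0,K_0>0$ such that the following data exist for arbitrarily large $d$:*

- *a smooth rational curve $\Gamma\subset X$;*
- *a metric $g$ and smooth functions $\chi,\rho$ on $X\setminus\Gamma$, with $\rho\to+\infty$ along $\Gamma$;*
- *forms $\theta_1,\theta_2$ and functions $\varphi_0,\dots,\varphi_k$ on $\{\rho\ge-3\}$.*

*They have the following properties.*

**(N1)** *On $\{\rho\ge-3\}$, every $L$-admissible pair satisfies $h_g(V,U)-\partial\bar\partial\chi(V)\ge c_0\,g(U)$ and*
$$d\,\partial\bar\partial\rho(V)-|\partial\rho|^2(V)+\sum_{i,j}\|\theta_i\|_g^2|\partial\varphi_j|^2(U)\ge\frac d2\sum_i|\theta_i|^2(U)+g(U).$$

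**(N2)** *At each point of $\{\rho\ge-3\}$ there are holomorphic coordinates in which $g\ge K_0^{-1}I$ and the $2$-jets of $g,\theta_i,\partial\varphi_j,\partial\rho$ are bounded by $K_0$.*

**(N3)** *The function $\rho$ has finitely many critical points. They are nondegenerate, lie in $\{\rho<-3\}$, and are not local maxima.*

**(N4)** *For arbitrarily large $T$, the restrictions of $g$ and $\chi$ to $\{\rho\le T+1\}$ extend to a smooth metric $g_T$ and a smooth function $\chi_T$ on $X$, with $e^{\chi_T}g_T$ being $L$-positive on $\Gamma\cup\{\rho\ge T\}$.*

*Proof.* Fix $d$ and $\Gamma$ as in Lemma 5.1, and take the data of Proposition 4.1. Choose a partition of unity $\pi_0+\pi_\infty=1$ near $\Gamma$, where in the chart $\Phi_0$ the function $\pi_0$ depends only on $y$, equals $1$ for $|y|\le\frac12$, and vanishes for $|y|\ge2$. For each model function or tensor $A$, and for $s\in\ell\mathbb N$, put
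$$A^{(s)}=\pi_0\,(\Phi_0D_{-s})_*A+\pi_\infty\,(\Phi_\infty D_{-s})_*A .$$
By periodicity, on each compact subset of a punctured neighbourhood of $\Gamma$, the object $A^{(s)}$ is independent of large $s$. For functions this holds up to an additive constant. This defines $g,\chi,\rho,\theta_i,\varphi_j$ on the punctured neighbourhood.

Read these objects in the charts $\Phi_0D_{-t}$ and $\Phi_\infty D_{-t}$, with $t\in\ell\mathbb N$, over a fixed compact range of $\tau$ containing a full period. By Lemma 5.2 and the Cauchy estimates, they converge smoothly to the periodic model as $t\to\infty$, again up to constants. So on a small enough punctured neighbourhood, (N1) holds and $\partial\rho\ne0$. Property (N2) also holds there after doubling $K_0$. This neighbourhood depends on $d$, but $c_0$ and $K_0$ do not.

Subtract a constant from $\rho$ so that $\Gamma\cup\{\rho\ge-3\}$ is a compact subset of this neighbourhood. Extend $g$ and $\chi$ arbitrarily over the rest of $X$. The rest is a compact manifold, each component of which has nonempty boundary. So $\rho$ extends over it as a Morse function without interior local maxima [Mi, Theorem 8.1]. This gives (N3).

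For (N4), use $g^{(s)}$ and $\chi^{(s)}$, the latter adjusted by a constant. Take $T=s-s_0$, with $s_0$ fixed and large. In the charts $\Phi_0D_{-s}$ and $\Phi_\infty D_{-s}$, the set $\Gamma\cup\{\rho\ge T\}$ lies in a fixed compact subset of $N$. There the data converge smoothly to the model as $s\to\infty$. Proposition 4.1(i) and openness finish the proof. ∎

## 6. Proof of Theorem 2.1

Apply Proposition 5.3 with $2L$ in place of $L$. We write $g,\chi$ also for $g_T,\chi_T$. In this section, pairs are $2L$-admissible for $g$ and are normalized by $g(U)=1$. We will choose $d$ first, then a number $Q\ge1$, and finally $T$.

**Step 1: the conformal factor.** Fix a smooth function $\kappa_0:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Choose a smooth function $y_Q$ on $\mathbb R$ with
$$y_Q(t)=-t/d\ \text{ for }t\ge0,\qquad y_Q'(t)=Q\ \text{ for }t\le-1,\qquad y_Q'\ge-1/d\ \text{ everywhere}.$$
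For $T>d$ and a small constant $c_1>0$, put
$$\kappa=\kappa_0\Big(\frac{T-\rho}d\Big),\qquad\lambda=c_1\exp\Big(\frac Td+y_Q(\rho)\Big).$$
Define $F$ by $F'(\rho)=d\cdot\kappa^2\lambda$ and $F=0$ for $\rho\ge T$. Then $f=F(\rho)-\chi$ is smooth on $X$, and
$$\partial\bar\partial F(\rho)=\kappa^2\lambda\,d\,\big(\partial\bar\partial\rho+y_Q'|\partial\rho|^2\big)-2\kappa_0\kappa_0'\,\lambda\,|\partial\rho|^2. \tag{6.1}$$
The last term is supported in $\{T-d\le\rho\le T\}$, where $\lambda\le ec_1$. Fix $c_1$, depending only on $n,c_0,K_0,L$, so that $ec_1\le c_0/4$ and this term has absolute value at most $c_0/4$ on $V$.

We will use the following observation repeatedly.

$(*)$ *For fixed $d$, $Q$ and $\rho$, we have $\lambda\to\infty$ uniformly on the compact set $\{\rho\le0\}$ as $T\to\infty$. The derivatives of $\log\lambda$ do not depend on $T$.*

**Step 2: corrugating the neck.** Consider the data
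$$g,\qquad\kappa\cdot\kappa_0(2\rho+5)\,\theta_i,\qquad\varphi_j,\qquad\lambda$$
on $\{-3\le\rho\le T\}$. Once $T$ is large in terms of $d$ and $Q$, they are $K_1$-bounded with $K_1$ independent of $d,Q,T$. On $\{0\le\rho\le T\}$ this follows from (N2) and $\lambda\ge c_1$. On $\{-3\le\rho\le0\}$ it follows from (N2) and $(*)$.

Apply Proposition 3.1 with $\eta=1/10$, padding the lists with zeros if necessary. We get a metric $g_1$ and a constant $\Lambda_1$ independent of $d,Q,T$. **Now fix $d\ge2\Lambda_1$.** By (N1) and (6.1), on $\{-2\le\rho\le T\}$,
$$h_{g_1}+\partial\bar\partial f(V)\ge\tfrac34c_0+\kappa^2\lambda\Big(1+(1+d\cdot y_Q')\,|\partial\rho|^2(V)\Big)-\tfrac1{10}\lambda .$$
The right side is positive, since at each point either $\kappa=1$ or $\lambda\le c_0/4$. Together with (N4), this gives
$$h_{g_1}+\partial\bar\partial f(V)>0\qquad\text{on }\Gamma\cup\{\rho\ge-2\}, \tag{6.2}$$
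$$h_{g_1}+\partial\bar\partial f(V)\ge\lambda\big(\tfrac9{10}+Qd\,|\partial\rho|^2(V)\big)\qquad\text{on }\{-2\le\rho\le-1\}. \tag{6.3}$$
By Proposition 3.1(b) and $(*)$, there is a constant $C_1$, independent of $Q$ and of large $T$, such that
$$h_{g_1}+\partial\bar\partial f(V)\ge\lambda\big(d\,\partial\bar\partial\rho(V)+Qd\,|\partial\rho|^2(V)-C_1\big)\qquad\text{on }\{\rho\le-2\}. \tag{6.4}$$
For large $T$, these statements remain valid with the same constants if $\rho$ is modified inside $\{\rho<-3\}$, with values still below $-3$.

**Step 3: preparing the rest of $X$.** Let $W=\{\rho\le-1\}$. Fix $C_2\ge1$ with $d\,\partial\bar\partial\rho\ge-(C_2-1)g$ on $W$. Fix finitely many real functions $\varphi'_j$ on $X$ with
$$\sum_j|\partial\varphi_j'|^2\ge2(C_1+2LC_2+1)\,g\qquad\text{on }W. \tag{6.5}$$

Let $\theta_1',\theta_2'$ be any smooth $(1,0)$-forms supported in $W$ with $\|\theta_i'\|_g\le1$. By $(*)$ and Proposition 3.1(b), the data $(g_1,\theta_i',\varphi_j',\lambda)$ are $K_2$-bounded on $W$ once $T$ is large. Here we use the coordinates of (N2) on $\{\rho\ge-3\}$ and a fixed finite atlas elsewhere. The constant $K_2$ does not depend on the $\theta_i'$, on $Q$, or on a modification of $\rho$ as above. These choices affect only how large $T$ must be.

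Let $\Lambda_2$ be the constant of Proposition 3.1 for $K_2$, the admissibility constant $4L$, and $\eta=1/10$.

We now modify $\rho$. By (N3), near each critical point there are real Morse coordinates in which
$$\rho=\mathrm{const}+x_1^2\pm x_2^2\pm\dots\pm x_{2n}^2.$$
Add $\xi(x)\gamma(x_1)$ to $\rho$. Here $\xi\ge0$ is a fixed cutoff equal to $1$ near $0$, and $\gamma$ is even and convex, with $\gamma(0)=0$, with $\sup|\gamma'|$ very small, and with $\gamma''(0)$ very large.

This creates no new critical points. Near $0$, the $x_1$-derivative $2x_1+\gamma'(x_1)$ vanishes only at $x_1=0$, and elsewhere the change is $C^1$-small. The Levi form changes by $\xi\gamma''|\partial x_1|^2$ plus an arbitrarily small term.

Take $\theta_2'$ to be a sum of suitable cutoffs of the forms $\partial x_1/\|\partial x_1\|_g$. It is supported in $\{\rho<-3\}$, has norm at most $1$, has norm $1$ near each critical point, and satisfies
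$$d\,\partial\bar\partial\rho\ge\Lambda_2|\theta_2'|^2-C_2\,g\qquad\text{on }W. \tag{6.6}$$

Let $\theta_1'$ be a cutoff of $\partial\rho/\|\partial\rho\|_g$, supported in $W$ and away from the critical points, such that $\|\theta_1'\|_g^2+\|\theta_2'\|_g^2\ge1$ on $\{\rho\le-2\}$. **Fix $Q$** so large that
$$Qd\,|\partial\rho|^2\ge\Lambda_2|\theta_1'|^2. \tag{6.7}$$
**Finally fix $T$** as in (N4), large enough for all the statements above.

**Step 4: corrugating the rest of $X$.** Apply Proposition 3.1 to $(g_1,\theta_i',\varphi_j',\lambda)$. We obtain a metric $g_2$, equal to $g_1$ outside $W$, with
$$h_{g_2}\ge h_{g_1}+\lambda\Big(\tfrac12\sum_{i,j}\|\theta_i'\|_g^2\,|\partial\varphi_j'|^2(U)-\tfrac15-\Lambda_2\sum_i|\theta_i'|^2(U)\Big).$$
We check the sign of $h_{g_2}+\partial\bar\partial f(V)$ in three regions.

- Outside $W$ it is positive by (6.2).
- On $\{-2\le\rho\le-1\}$ we have $\theta_2'=0$. By (6.3) and (6.7), it is at least $\frac7{10}\lambda$.
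- On $\{\rho\le-2\}$ it is at least $\frac45\lambda$, by (6.4)–(6.7) and $g(V)\le2L$.

Since $0.81\,g\le g_2\le1.21\,g$, every $L$-admissible pair for $g_2$ is $2L$-admissible for $g$. By (2.2), the metric $e^{-f}g_2$ is $L$-positive on $X$. This proves Theorem 2.1, and hence Theorem A. ∎
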